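\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\defi}[1]{{\upshape\sffamily #1}}
\newcommand{\bw}{\bigwedge\nolimits}
\newcommand{\oo}{\otimes}
\newcommand{\la}{\lambda}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sch}{\mathbb{S}}
\newcommand{\Par}{\mathcal{P}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sg}{\mathfrak{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Relations between minors via polarization operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

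\begin{abstract}
We give a short proof of the theorem of Huang--Perlman--Polini--Raicu--Sammartano on the minimal relations between the $2\times 2$ minors of a generic matrix. Howe duality turns the problem into one about the polarization operators of $\gl_d$, and two identities among these operators rule out minimal relations of degree $d\geq 4$. The same proof finds the minimal relations between the $t\times t$ minors, and between the $t\times t$ permanents, for every $t$. They are quadrics and cubics, as Bruns--Conca--Varbaro predicted for minors, but for $t\geq 4$ there are more cubics than conjectured.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Listing the $2\times 2$ minors of an $m\times n$ matrix defines a map
\[
\Lambda_2:\Hom(\CC^m,\CC^n)\longrightarrow\Hom\left(\bw^2\CC^m,\bw^2\CC^n\right),\qquad g\mapsto \bw^2 g,
\]
and the polynomials that vanish on its image are the relations between these minors. For $m=2$ the image is the cone over a Grassmannian, and the Pl\"ucker quadrics generate all relations. Cubics are needed already for $3\times 4$ matrices. Bruns, Conca and Varbaro found quadratic and cubic minimal relations between $t\times t$ minors, and conjectured that their list is complete \cite[Conjecture~2.12]{BCV}. Huang, Perlman, Polini, Raicu and Sammartano proved this for $t=2$ \cite{HPPRS}. Our purpose is to give a short, self-contained proof of their theorem.

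Let $V_1,V_2$ be complex vector spaces of dimensions $m,n$, and put $\GL=\GL(V_1)\times\GL(V_2)$. Inside $S=\Sym(V_1\oo V_2)$, the span of the $2\times 2$ minors is $W=\bw^2V_1\oo\bw^2V_2$. The subalgebra $A\subseteq S$ generated by $W$ is a quotient of $R=\Sym(W)$, and the space of minimal relations of degree $d$ is $\Tor_1^R(A,\CC)_d$. In terms of the \defi{Schur functors} $\Sch_\la$, it is described as follows.

\begin{theorem}[{\cite[Theorem~1.1]{HPPRS}}]\label{thm:minors}
The group $\Tor_1^R(A,\CC)_d$ vanishes unless $d=2$ or $d=3$, and as $\GL$-representations
\begin{align*}
\Tor_1^R(A,\CC)_2&=\Sch_{1,1,1,1}V_1\oo\Sch_{2,2}V_2\ \oplus\ \Sch_{2,2}V_1\oo\Sch_{1,1,1,1}V_2,\\
\Tor_1^R(A,\CC)_3&=\Sch_{3,1,1,1}V_1\oo\Sch_{2,2,2}V_2\ \oplus\ \Sch_{2,2,2}V_1\oo\Sch_{3,1,1,1}V_2.
\end{align*}
\end{theorem}

Our argument is the same for minors of any size, and for (generalized) permanents, so we treat all these cases together. From now on we fix $t\geq 1$, and we choose one of the two settings
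\[
\text{minors: }\ F=\bw^t,\ \ L_\la=\Sch_{\la'};\qquad\qquad\text{permanents: }\ F=\Sym^t,\ \ L_\la=\Sch_\la.
\]
Here $\la'$ is the conjugate of the partition $\la$. We put $W=FV_1\oo FV_2\subseteq S$, and define $R$ and $A$ from $W$ as before. For a partition $\la=(\la_1,\la_2,\la_3)$ of $3t$, possibly with zero parts, we set
\[
\la^*=(2t-\la_3,\ 2t-\la_2,\ 2t-\la_1).
\]
This is a partition exactly when $\la_1\leq 2t$, and it equals $\la$ exactly when $\la_2=t$.

\begin{theorem}\label{thm:general}
In either setting, $\Tor_1^R(A,\CC)_d$ vanishes unless $d=2$ or $d=3$, and
\begin{align}
\Tor_1^R(A,\CC)_2&=\bigoplus_{\substack{0\leq u,v\leq t\\ u\neq v,\ u+v\text{ even}}}L_{(t+u,t-u)}V_1\oo L_{(t+v,t-v)}V_2,\label{eq:quadrics}\\
\Tor_1^R(A,\CC)_3&=\bigoplus_{\substack{\la=(\la_1,\la_2,\la_3)\vdash 3t\\ \la_1\leq 2t,\ \la_2\neq t}}L_\la V_1\oo L_{\la^*}V_2.\label{eq:cubics}
\end{align}
\end{theorem}

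For $t=2$ the first sum runs over $(u,v)=(2,0),(0,2)$, and the second runs over the partitions $(4,1,1)$ and $(3,3,0)$, which are exchanged by $\la\mapsto\la^*$. For minors this is Theorem~\ref{thm:minors}, and for permanents it is \cite[Theorem~1.2]{HPPRS}.

The only earlier proof of Theorem~\ref{thm:minors} that we know is the one in \cite{HPPRS}. It computes Koszul homology from the Lascoux resolution, studies a filtration of the second Veronese subring of $S$ by the Kempf--Weyman technique and Bott's theorem, and concludes by an induction on $(m,n)$ using subspace varieties. For degrees $d\leq 4$ it quotes \cite{BCV}, where quartics are excluded by computations with Young symmetrizers. We use none of these results. Our proof needs the formulas of Cauchy and Pieri and the double centralizer theorem, and it has three steps.

\medskip

\noindent{\bf Step 1.} Let $H$ be the algebra of $\GL(V)$-equivariant endomorphisms of $(FV)^{\oo d}$. Let $B$ be the subalgebra generated by the permutations of the factors and by the elements that act on only $d-1$ factors. We show that $\Tor_1^R(A,\CC)_d$ is dual to the centralizer of $B$ modulo the centralizer of $H$.

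\medskip

\noindent{\bf Step 2.} By Howe duality, $H$ is generated by cyclic products of polarization operators $e_{ij}$. For $d\geq 3$, one commutator identity shows that $H$ is generated by $B$ and the single element $c=e_{12}e_{23}\cdots e_{d1}$. For $d\geq 4$, a second identity shows that $c\in B$. Hence $B=H$, and there are no minimal relations of degree $d$.

\medskip

\noindent{\bf Step 3.} For $d=2,3$ the simple $H$-modules remain simple over $B$. The minimal relations correspond to the pairs that become isomorphic over $B$, and we list these pairs.

\medskip

Several ingredients come from earlier work. The quadrics \eqref{eq:quadrics} were found in \cite{BCV}, as were the cubics \eqref{eq:cubics} for $t\leq 3$ and some of the cubics for larger $t$. The passage to tensor powers and the comparison of partitions through their predecessors under Pieri's rule also appear there. As in \cite{HPPRS}, we regard $\Tor$ as a polynomial functor. It is known that cyclic products generate the centralizer of a Cartan subalgebra in type~A, see for instance \cite[Section~3]{CLMZ}. Our treatment of $d=3$ rests on two observations that appear, in a different context, in the work of Millson and Toledano Laredo \cite[Theorem~1.3 and the discussion following it]{MTL}. The first is that for $\mathfrak{sl}_3$ this centralizer is generated by its elements of degree at most two together with the center. The second is that the Chevalley involution fixes the elements $e_{ij}e_{ji}+e_{ji}e_{ij}$. We prove all of these facts in the form in which we use them. To our knowledge, the equality $B=H$ for $d\geq4$ is new, and so is the complete list of minimal relations for $t\geq 3$.

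\medskip

\noindent{\bf Organization.} Section~\ref{sec:prelim} states the classical facts that we need. Steps 1, 2 and 3 are carried out in Sections~\ref{sec:centralizers}, \ref{sec:generators} and~\ref{sec:proof}. In Section~\ref{sec:conjecture} we compare Theorem~\ref{thm:general} with the conjecture of \cite{BCV}.

\section{Preliminaries}\label{sec:prelim}

This section fixes notation and collects some standard representation theory. Vector spaces are complex and finite dimensional, and subalgebras contain the identity.

\subsection{Partitions and Schur functors}\label{subsec:schur}

Let $\Par(d)$ be the set of partitions of $td$ with at most $d$ parts. If $\dim V\geq td$, then the $L_\la V$ with $\la\in\Par(d)$ are non-zero, irreducible and pairwise non-isomorphic representations of $\GL(V)$. We have $F=L_{(t)}$, and in both settings \defi{Pieri's rule} \cite[Corollary~2.3.5]{Wey} reads
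\begin{equation}\label{eq:pieri}
L_\nu V\oo FV=\bigoplus_{\substack{|\la|=|\nu|+t\\ \la_1\geq\nu_1\geq\la_2\geq\nu_2\geq\cdots}}L_\la V.
\end{equation}

\subsection{Polynomial functors}\label{subsec:functors}

We view $S$ as the ring of polynomial functions on $\Hom(V_1,V_2^\vee)$, and $R$ as the ring of polynomial functions on $W^\vee=\Hom(FV_1,F(V_2^\vee))$. The map $R\to S$ is the pull-back along $g\mapsto Fg$. If $I$ denotes its kernel, then
\[
\Tor_1^R(A,\CC)_d=I_d/WI_{d-1}.
\]
This is zero for $d\leq 1$, because $W$ is a subspace of $S$. For every $d$ it is a subquotient of $\Sym^d(FV_1\oo FV_2)$, functorially in $(V_1,V_2)$, so it is a polynomial functor of bidegree $(td,td)$. Such a functor is a direct sum of functors $\Sch_\alpha V_1\oo\Sch_\beta V_2$ with $|\alpha|=|\beta|=td$ \cite[Chapter~I, Appendix~A]{Mac}. The multiplicities can be read off from any one pair of spaces of dimension at least $td$. We may therefore fix $d\geq 2$, and assume throughout the proof that
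\[
V_1=V,\qquad V_2=V^\vee,\qquad\dim V\geq td.
\]

\subsection{Howe duality}\label{subsec:howe}

We use the \defi{double centralizer theorem} in the following form. Suppose that a group or a Lie algebra acts on $\bigoplus_\alpha U_\alpha\oo M_\alpha$ through pairwise non-isomorphic irreducible representations $U_\alpha$. Then its operators generate the algebra $\prod_\alpha\End(U_\alpha)\oo\id$. This algebra and $\prod_\alpha\id\oo\End(M_\alpha)$ are the centralizers of each other.

Let $P=\bw^{td}(V\oo\CC^d)$ for minors, and $P=\Sym^{td}(V\oo\CC^d)$ for permanents. \defi{Cauchy's formula} (\cite[Corollary~2.3.3]{Wey}, see also \cite{How}) decomposes $P$ under $\GL(V)\times\GL_d$ as
\begin{equation}\label{eq:cauchy}
P=\bigoplus_{\la\in\Par(d)}L_\la V\oo\Sch_\la\CC^d.
\end{equation}
The matrix units of $\gl_d$ act on $P$ by the \defi{polarization operators} $e_{ij}$, which satisfy
\begin{equation}\label{eq:bracket}
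[e_{ij},e_{kl}]=\delta_{jk}e_{il}-\delta_{li}e_{kj}.
\end{equation}
Let $N\subseteq P$ and $M_\la\subseteq\Sch_\la\CC^d$ be the weight spaces of weight $(t,\dots,t)$, that is, the subspaces on which every $e_{ii}$ acts by $t$. Since $V\oo\CC^d=V^{\oplus d}$, we have $N=(FV)^{\oo d}$, and \eqref{eq:cauchy} gives
\begin{equation}\label{eq:N}
N=(FV)^{\oo d}=\bigoplus_{\la\in\Par(d)}L_\la V\oo M_\la.
\end{equation}

\section{Minimal relations and centralizers}\label{sec:centralizers}

In this section we express the minimal relations of degree $d$ through two algebras of operators on $N$. The larger one is
\[
H=\End_{\GL(V)}(N)=\prod_{\la\in\Par(d)}\End(M_\la).
\]
For $1\leq k\leq d$, let $H^{(k)}\subseteq H$ be the copy of $\End_{\GL(V)}\bigl((FV)^{\oo(d-1)}\bigr)$ that acts on the factors of $N$ other than the $k$-th. The symmetric group $\Sg_d$ acts on $N$ by permuting the factors, and the $H^{(k)}$ are conjugate under this action. The smaller algebra is
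\[
B=\text{the subalgebra of $H$ generated by $\Sg_d$ and $H^{(1)},\dots,H^{(d)}$}.
\]

\begin{theorem}\label{thm:tor}
We have
\[
\Tor_1^R(A,\CC)_d=\bigoplus_{\la,\mu\in\Par(d)}(L_\la V_1\oo L_\mu V_2)^{\oplus m_{\la,\mu}},
\]
where $m_{\la,\mu}=\dim\Hom_B(M_\la,M_\mu)-\dim\Hom_H(M_\la,M_\mu)$.
\end{theorem}

\begin{proof}
The dual of $W^{\oo d}$ is $\End(FV)^{\oo d}=\End(N)$. The dual of its quotient $R_d$ is the subspace of symmetric tensors, which is $\End_{\Sg_d}(N)$. We compute the annihilators of $I_d$ and of $WI_{d-1}$ in this space.

A form $f\in R_d$ lies in $I_d$ if and only if $f(Fg)=\langle f,(Fg)^{\oo d}\rangle$ vanishes for all $g$ in the dense subset $\GL(V)$ of $\End(V)$. Thus $I_d^\perp$ is the span of the operators by which $\GL(V)$ acts on $N$, and the double centralizer theorem gives
\[
I_d^\perp=\End_H(N).
\]
The same statement in degree $d-1$ shows that $I_{d-1}^\perp\oo\End(FV)=\End_{H^{(d)}}(N)$. A symmetric tensor annihilates $WI_{d-1}$ if and only if its contraction with each $w\in W$ in the last factor lies in $I_{d-1}^\perp$. Therefore
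\[
(WI_{d-1})^\perp=\End_{\Sg_d}(N)\cap\bigl(I_{d-1}^\perp\oo\End(FV)\bigr)=\End_B(N),
\]
and the dual of $I_d/WI_{d-1}$ is $\End_B(N)/\End_H(N)$. By \eqref{eq:N}, this quotient equals
\[
\bigoplus_{\la,\mu\in\Par(d)}\Hom(L_\la V,L_\mu V)\oo\frac{\Hom_B(M_\la,M_\mu)}{\Hom_H(M_\la,M_\mu)}.
\]
The groups $\GL(V_1)$ and $\GL(V_2)$ act on $\End(N)$ through the source and the target respectively. As a $\GL$-representation, $\Hom(L_\la V,L_\mu V)$ is then dual to $L_\la V_1\oo L_\mu V_2$.
\end{proof}

\section{Generators for the centralizer}\label{sec:generators}

We assume in this section that $d\geq 3$, and we compare $B$ with $H$. The result below is the heart of the proof.

\begin{theorem}\label{thm:generation}
If $d\geq 4$ then $B=H$. If $d=3$ then $H$ is generated by $B$ and one element that acts on each $M_\la$ by a scalar.
\end{theorem}

A word $e_{i_1j_1}\cdots e_{i_rj_r}$ is \defi{balanced} if every index occurs as often among the $i$'s as among the $j$'s. Balanced words preserve $N$ and commute with $\GL(V)$, so we regard them as elements of $H$. The basic examples are the \defi{cycles}
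\[
c(i_1,\dots,i_r)=e_{i_1i_2}e_{i_2i_3}\cdots e_{i_ri_1},\qquad i_1,\dots,i_r\text{ distinct}.
\]
On $N$ we have $c(i)=e_{ii}=t$. A cycle is \defi{long} if $r=d$. For $x,y\in H$ we write $x\equiv y$ when $x-y\in B$.

\begin{lemma}\label{lem:words}
Balanced words have the following properties.
\begin{enumerate}
\item They span $H$.
\item Those that omit at least one of the indices $1,\dots,d$ generate $B$. In particular, $B$ contains every balanced word of length less than $d$.
\item Reordering the letters of a balanced word changes it by a linear combination of shorter balanced words. Every balanced word lies in the algebra generated by the cycles on its own set of indices.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Extend $h\in H$ to $P$ by zero on the other weight spaces. The extension commutes with $\GL(V)$, so by \eqref{eq:cauchy} and the double centralizer theorem it is a linear combination of words. The unbalanced words send $N$ into other weight spaces, so the balanced terms add up to $h$ on $N$.

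(2) Write the exterior or symmetric algebra of $V^{\oplus d}$ as the tensor product of that of $V^{\oplus(d-1)}$ and that of the $k$-th summand $V$. (For exterior algebras this reordering introduces an overall sign on $N$, which has no effect on operators.) The $e_{ij}$ with $i,j\neq k$ act only on the first factor. By (1) with $d-1$ in place of $d$, the balanced words that omit $k$ therefore span $H^{(k)}$. The $H^{(k)}$ generate $B$, since for $d\geq 3$ every transposition lies in one of them. Finally, a balanced word of length $r$ involves at most $r$ indices.

(3) The first claim follows from \eqref{eq:bracket}, which also shows that the shorter words involve no new indices. For the second, draw an arrow $i\to j$ for each letter $e_{ij}$. Each vertex has as many incoming as outgoing arrows, so the arrows can be partitioned into directed cycles. The word can thus be reordered into a product of cycles, and we conclude by induction on its length.
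\end{proof}

\begin{lemma}\label{lem:long}
Every long cycle is congruent to $c=c(1,2,\dots,d)$. Consequently, $H$ is generated by $B$ and $c$.
\end{lemma}

\begin{proof}
By parts (2) and (3) of Lemma~\ref{lem:words}, rotating the entries of a long cycle does not change its class modulo $B$. Write $c(2,\dots,d)=e_{23}\,w\,e_{d2}$, where $w=e_{34}\cdots e_{d-1,d}$ (and $w=1$ if $d=3$). From \eqref{eq:bracket} we get
\[
[e_{12},\,e_{23}we_{d2}]=e_{13}we_{d2},\qquad[e_{21},\,e_{23}we_{d2}]=-e_{23}we_{d1}.
\]
Since $c(1,2)=e_{12}e_{21}$, the Leibniz rule gives our first identity:
\begin{equation}\label{eq:first}
[c(1,2),\,c(2,\dots,d)]=c(1,3,\dots,d,2)-c(1,2,3,\dots,d).
\end{equation}
The left side lies in $B$. After a rotation, we obtain $c(2,1,3,\dots,d)\equiv c(1,2,3,\dots,d)$. The same calculation applies to any ordering of the indices. The class of a long cycle is therefore unchanged by rotations and by exchanging the first two entries, and these moves generate all permutations of the entries. This proves the first claim. The second follows because, by Lemma~\ref{lem:words}, the cycles generate $H$ and those that are not long lie in $B$.
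\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generation}]
Suppose that $d=3$. The cubic Casimir operator $z=\sum_{i,j,k}e_{ij}e_{jk}e_{ki}$ commutes with $\gl_3$ by \eqref{eq:bracket}, so it acts by a scalar on each $\Sch_\la\CC^3$, and hence on each $M_\la$. Six of its terms are long cycles and the others omit an index, so $z\equiv 6c$. By Lemma~\ref{lem:long}, $B$ and $z$ generate $H$.

Suppose now that $d\geq 4$. The product $c\cdot c(d-1,1)$ ends with the letters $e_{d-1,d}\,e_{d,1}\,e_{d-1,1}\,e_{1,d-1}$. By \eqref{eq:bracket}, $e_{d-1,1}$ commutes with the two letters before it. Moving it past them gives our second identity:
\begin{equation}\label{eq:second}
c(1,\dots,d)\cdot c(d-1,1)=c(1,\dots,d-1)\cdot c(d-1,d,1).
\end{equation}
As $d\geq 4$, both factors on the right lie in $B$. Renaming the indices, we find for any $i\neq j$ a long cycle $c'$ with $c'\cdot c(i,j)\in B$. Since $c-c'$ and $c(i,j)$ lie in $B$, so does $c\cdot c(i,j)$. Summing over $i\neq j$, we get
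\[
c\,\Omega\in B,\qquad\text{where}\quad\Omega=\sum_{i\neq j}e_{ij}e_{ji}\in B.
\]

It remains to divide by $\Omega$. Choose a Hermitian inner product on $P$ that is invariant under the unitary group $U(d)$, so that $e_{ji}$ is the adjoint of $e_{ij}$. Then $\Omega$ is self-adjoint, hence diagonalizable on $N$, and
\[
\langle\Omega v,v\rangle=\sum_{i\neq j}\|e_{ji}v\|^2\qquad\text{for }v\in N.
\]
If $\Omega v=0$, then $e_{d1}v=0$ and so $cv=0$. Let $p$ be a polynomial with $p(x)=1/x$ for each non-zero eigenvalue $x$ of $\Omega$. The operators $c$ and $c\,\Omega\,p(\Omega)$ agree on every eigenspace of $\Omega$ in $N$, so $c=(c\,\Omega)\,p(\Omega)\in B$. By Lemma~\ref{lem:long}, $B=H$.
\end{proof}

\section{The proof of Theorem~\ref{thm:general}}\label{sec:proof}

We now compute the multiplicities $m_{\la,\mu}$ of Theorem~\ref{thm:tor}. The non-zero $M_\la$ are pairwise non-isomorphic simple $H$-modules, so for them $\dim\Hom_H(M_\la,M_\mu)=\delta_{\la\mu}$.

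\subsection{The case $d\geq 4$}

Here $B=H$ by Theorem~\ref{thm:generation}. Every $m_{\la,\mu}$ is zero, and $\Tor_1^R(A,\CC)_d=0$.

\subsection{The case $d=2$}

Since $FV$ is irreducible, $H^{(1)}=H^{(2)}=\CC$, and $B$ is generated by the exchange of the two factors of $N$. Up to an overall sign, this exchange is the action of $s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in\GL_2$. The elements of $\Par(2)$ are the partitions $\la=(t+u,t-u)$ with $0\leq u\leq t$, and
\[
\Sch_\la\CC^2=\left(\bw^2\CC^2\right)^{\oo(t-u)}\oo\Sym^{2u}\CC^2.
\]
If $x,y$ is the standard basis of $\CC^2$, then $M_\la$ is the line spanned by $(x\wedge y)^{\oo(t-u)}\oo x^uy^u$, and $s$ acts on it by $(-1)^{t-u}$. For $\mu=(t+v,t-v)$, it follows that $m_{\la,\mu}=1$ if $u\neq v$ and $u+v$ is even, and that $m_{\la,\mu}=0$ otherwise. This proves \eqref{eq:quadrics}.

\subsection{The case $d=3$}

By Schur's lemma, the next statement gives $m_{\la,\mu}=1$ if $\mu=\la^*\neq\la$, and $m_{\la,\mu}=0$ otherwise. This is \eqref{eq:cubics}, so it completes the proof of Theorem~\ref{thm:general}, and with it that of Theorem~\ref{thm:minors}.

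\begin{lemma}\label{lem:cubics}
For $\la\in\Par(3)$, the $B$-module $M_\la$ is non-zero and simple. For $\la,\mu\in\Par(3)$, we have $M_\la\cong M_\mu$ as $B$-modules if and only if $\mu=\la$ or $\mu=\la^*$.
\end{lemma}

\begin{proof}
Write $\la=(t+a,\,t+b-a,\,t-b)$, and note that exchanging $a$ and $b$ turns $\la$ into $\la^*$. For $0\leq u\leq t$, let $\pi_u$ be the equivariant projection of $FV\oo FV$ onto its summand $L_{(t+u,t-u)}V$. The element $\pi_u\oo\id\in B$ is non-zero on $M_\la$ if and only if $L_\la V$ occurs in $L_{(t+u,t-u)}V\oo FV$. By \eqref{eq:pieri}, this means that $\la_1\geq t+u\geq\la_2\geq t-u\geq\la_3$, or equivalently
\begin{equation}\label{eq:interval}
|a-b|\leq u\leq\min(a,b).
\end{equation}
Because $\la$ is a partition, we have $b\leq 2a$, $a\leq 2b$ and $b\leq t$. Thus \eqref{eq:interval} defines a non-empty interval in $\{0,\dots,t\}$, and $M_\la\neq 0$. By Theorem~\ref{thm:generation}, every $B$-submodule of $M_\la$ is an $H$-submodule, so $M_\la$ is simple over $B$.

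The interval \eqref{eq:interval} depends only on the isomorphism class of the $B$-module $M_\la$, and its endpoints determine the unordered pair $\{a,b\}$. Hence $M_\la\cong M_\mu$ forces $\mu\in\{\la,\la^*\}$.

Conversely, suppose that $\la^*\in\Par(3)$. The operators $e'_{ij}=2t\delta_{ij}-e_{ji}$ on $\Sch_\la\CC^3$ again satisfy \eqref{eq:bracket}, so they define a second irreducible action of $\gl_3$ on this space. A vector of weight $\alpha$ for the first action has weight $(2t,2t,2t)-\alpha$ for the second. The second action therefore has highest weight $\la^*$, and its weight space $M_{\la^*}$ is the subspace $M_\la$. On this subspace, for $i\neq j$,
\[
e'_{ij}e'_{ji}=e_{ji}e_{ij}=e_{ij}e_{ji}-(e_{ii}-e_{jj})=e_{ij}e_{ji}.
\]
As $d=3$, Lemma~\ref{lem:words} shows that the cycles $c(i,j)$ generate $B$. Hence $M_{\la^*}\cong M_\la$ as $B$-modules.
\end{proof}

\section{Minors of larger size}\label{sec:conjecture}

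We close by comparing Theorem~\ref{thm:general}, for $F=\bw^t$, with \cite[Conjecture~2.12]{BCV}, which is restated in the introduction of \cite{BV}. The conjectured quadrics are those of \eqref{eq:quadrics}. The conjectured cubics are the representations $L_\la V_1\oo L_{\la^*}V_2$ for which $\la$ or $\la^*$ is one of
\begin{align*}
&(t+2u,\,t-u,\,t-u),&&1\leq u\leq\lfloor t/2\rfloor,\\
&(t+2u-1,\,t-u+1,\,t-u),&&2\leq u\leq\lceil t/2\rceil.
\end{align*}
These are exactly the summands of \eqref{eq:cubics} with $\min(\la_1-\la_2,\la_2-\la_3)\leq 1$.

\begin{corollary}
For all $t,m,n$, the relations between the $t\times t$ minors of a generic $m\times n$ matrix are generated in degree at most $3$. The list in \cite[Conjecture~2.12]{BCV} is complete for $t\leq 3$. It is incomplete when $t\geq 4$, $m\geq t+4$ and $n\geq t+3$.
\end{corollary}

\begin{proof}
The first claim is part of Theorem~\ref{thm:general}. A partition $\la=(t+a,t+b-a,t-b)$ that occurs in \eqref{eq:cubics} has $a\neq b$ and $a,b\leq t$. Therefore
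\[
\min(\la_1-\la_2,\la_2-\la_3)=2\min(a,b)-\max(a,b)\leq t-2,
\]
which settles the case $t\leq 3$. For $t\geq 4$, take $\la=(t+4,t-1,t-3)$, so that $\la^*=(t+3,t+1,t-4)$. The corresponding summand of \eqref{eq:cubics} is not on the list, and it is non-zero when $m\geq t+4$ and $n\geq t+3$.
\end{proof}

\begin{remark}
The cubics can also be seen directly. Take $V=\CC^{2t}$, $V_1=V$ and $V_2=V^\vee$, and regard the Hodge star operator $\star$ as a point of $W^\vee=\End(\bw^tV)$. It conjugates $\bw^tg$ to $\det(g)\cdot\bw^t(g^{\mathsf T})^{-1}$. Hence $\star^{\oo d}$ carries the $L_\la V$-isotypic component of $(\bw^tV)^{\oo d}$ onto the component indexed by $(2t-\la_d,\dots,2t-\la_1)$. For $d=2$ every component is preserved, so the quadrics \eqref{eq:quadrics} vanish at $\star$. For $\la$ as in \eqref{eq:cubics} and $\phi\in W^\vee$, consider the block of $\phi^{\oo3}$ that maps the $\la$-component to the $\la^*$-component. Its entries are cubics in $\phi$ that vanish at every $\bw^tg$. They do not all vanish at $\star$, so they do not all follow from the quadrics.
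\end{remark}

\end{document}
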